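\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pat}{pat}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\E{\mathbb E}\def\D{\mathbb D}\def\Zh{\widehat{\mathbb Z}}
\def\bG{\mathbf G}\def\cP{\mathcal P}\def\cG{\mathcal G}
\def\eps{\varepsilon}\def\one{\mathbf 1}
\numberwithin{equation}{section}

\title{Three consecutive integers with the same exponent pattern}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega(n)$ be the number of prime factors of~$n$, counted with multiplicity. We prove that $\Omega(n)=\Omega(n+1)=\Omega(n+2)$ for infinitely many~$n$. More generally, for any three distinct integers $h_1,h_2,h_3$ there are infinitely many~$n$ such that the prime factorizations of $n+h_1$, $n+h_2$ and $n+h_3$ have the same multiset of exponents.
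\end{abstract}

\section{Introduction}

By the \textsl{exponent pattern} of a positive integer $n=p_1^{a_1}\cdots p_r^{a_r}$ we mean the multiset $\{a_1,\ldots,a_r\}$. For example, $33$, $34$ and $35$ all have pattern $\{1,1\}$. The pattern determines
$$
\omega(n)=r,\qquad \Omega(n)=a_1+\cdots+a_r,\qquad d(n)=(a_1+1)\cdots(a_r+1).
$$

Erdős and Mirsky~\cite{EM} asked whether $d(n)=d(n+1)$ infinitely often. Heath-Brown~\cite{HB} proved this, and his method applies to~$\Omega$ as well; the case of~$\omega$ is due to Schlage-Puchta~\cite{SP}. Goldston, Graham, Pintz and Yıldırım~\cite{GGPY} showed that $n$ and $n+1$ infinitely often both have pattern $\{2,1,1,1\}$; for an arbitrary shift see~\cite{GGP}. Tao and Teräväinen~\cite{TT} have obtained, at almost all scales, asymptotic formulas for the number of solutions of $f(n)=f(n+1)$ with $f=\omega,\Omega,d$.

Much less is known about three integers. Hildebrand~\cite{Hi} proved that $\Omega(n)$, $\Omega(n+1)$, $\Omega(n+2)$ infinitely often have the same parity, and results modulo~$3$ are given in~\cite{TTv}. The closest result on equalities is that of Goldston, Panidapu and Schettler \cite[Theorem~4]{GPS}: for \emph{some} $1\le a<b\le 9$ the integers $n$, $n+a$, $n+b$ infinitely often have pattern $\{3,2,1,1,1,1\}$. As they point out, the equation $d(n)=d(n+a)=d(n+b)$ had not been shown to have infinitely many solutions for any specified pair $(a,b)$. Here we settle the case of consecutive integers.

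\begin{theorem}\label{thcons}
There are infinitely many positive integers~$n$ such that
$$
\Omega(n)=\Omega(n+1)=\Omega(n+2).
$$
They can be chosen so that the same equalities hold for~$\omega$ and for~$d$.
\end{theorem}

This is a special case of our main theorem, which covers all triples of shifts.

\begin{theorem}\label{thmain}
Let $h_1<h_2<h_3$ be integers. Then there are infinitely many positive integers~$n$ such that $n+h_1$, $n+h_2$ and $n+h_3$ have the same exponent pattern.
\end{theorem}

The proof gives, for arbitrarily large~$x$, at least $x(\log\log x)^{-C}$ such $n\le x$, where $C$ depends on the shifts (Remark~\ref{requant}). In contrast with \cite{GGPY,GPS}, the common pattern is not fixed: it has about $\log\log n$ entries. We prove nothing about four shifts.

The proof combines sieve methods, Kneser's inequality, idempotent ultrafilters, and known theorems on short averages and two-point correlations of multiplicative functions. No estimate for three-point correlations is needed.

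As in~\cite{HB}, we consider many integers $N+b_1,\ldots,N+b_V$, arranged so that many triples among them have the form $r(n+h_1)$, $r(n+h_2)$, $r(n+h_3)$. For pairs one concludes by the box principle. For triples this is impossible: if each integer is coloured by its last non-zero ternary digit, no triple $rn,r(n+1),r(n+2)$ is monochromatic. We use instead a density theorem, which applies to sets of local density greater than $2/7$. We weight~$N$ so that all the $N+b_i$ have equally many small prime factors, and look at those with exactly two large ones. Relative to a linear sieve majorant they have density at least $0.29$, which exceeds $2/7$. To know that this density is attained locally we need pair correlations in the presence of the weight. The weight is supported on a set of density zero, and most of the analytic work goes into removing it.

Several ideas are borrowed. Kneser's inequality was applied to three consecutive integers, with threshold $1/3$, by Tao and Teräväinen~\cite{TTv}. It was combined with Green's transference method~\cite{Gr} by Matomäki, Maynard and Shao~\cite{MMS}. Section~\ref{sshifts} uses the construction of arithmetic Kakeya sets from quadratic residues, as in Green and Ruzsa~\cite{GR}. In Section~\ref{sremove}, the application of the Cauchy--Schwarz inequality and the change of variables that follows it come from~\cite{OAI}, while Lemma~\ref{lsplit} follows the method of Maier and Tenenbaum~\cite{MT}. Lemma~\ref{lentropy} is a form of Tao's entropy decrement argument~\cite{Ta}.

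Section~\ref{sknown} states the results that we quote. Sections~\ref{spoly} and~\ref{sshifts} contain the combinatorial part of the proof, and Sections~\ref{ssieve} to~\ref{spairs} the analytic part. They are put together in Section~\ref{sproof}.

\subsection{Conventions}

\begin{itemize}
\item $p$ is a prime, $e(\theta)=e^{2\pi i\theta}$, and $\gamma$ is Euler's constant;
\item $\alpha=h_2-h_1$, $\beta=h_3-h_2$ and $(k_1,k_2,k_3)=(\beta,-\alpha-\beta,\alpha)$;
\item $h_j'=(h_j-h_1)/\gcd(\alpha,\beta)$, so that the integer solutions of $\sum k_jx_j=0$ are $x_j=x+h_j'r$ with $x,r\in\Z$;
\item compact groups carry their Haar probability measure;
\item periodic functions on~$\Z$ are also viewed as functions on the profinite completion~$\Zh$, and $\E$ denotes their mean value.
\end{itemize}

\section{Known results}\label{sknown}

Let $\mathcal Q$ be a set of primes not exceeding~$z$, and let $D=z^s$. \textsl{Sieve weights} of level~$D$ are real numbers $\lambda_d^\pm\in[-1,1]$, supported on square-free $d\le D$ composed of primes of~$\mathcal Q$, such that
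$$
\sum_{d\mid m}\lambda_d^-\le \one[m\text{ has no prime factor in }\mathcal Q]\le\sum_{d\mid m}\lambda_d^+ .
$$
By the Fundamental Lemma \cite[Lemma~6.3]{IK}, for large~$s$ they can be chosen so that, for every~$k$,
\begin{equation}\label{efund}
\sum_{(d,k)=1}\frac{\lambda_d^\pm}{d}=\bigl(1+O(e^{-s})\bigr)\prod_{p\in\mathcal Q,\ p\nmid k}\Bigl(1-\frac1p\Bigr).
\end{equation}
For $s=3$ and $z\to\infty$, the linear sieve \cite[Chapters 11 and 12]{FI} gives upper bound weights with
\begin{equation}\label{elin}
\sum_d\frac{\lambda_d^+}{d}\le\Bigl(\frac{2e^\gamma}3+o(1)\Bigr)\prod_{p\in\mathcal Q}\Bigl(1-\frac1p\Bigr).
\end{equation}

We use Kneser's inequality~\cite{Kn} in the following form (see \cite[Section~1]{CI}). If $S,S'$ have positive measure in a compact connected abelian group, then
\begin{equation}\label{ekneser}
\operatorname{meas}\{\one_S*\one_{S'}>0\}\ge\min\{1,\operatorname{meas}S+\operatorname{meas}S'\}.
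\end{equation}

The prime number theorem gives, uniformly in $0<|t|\le1$ and in~$w$,
\begin{equation}\label{epit}
\sum_{e^{1/|t|}<p\le w}p^{-1+it}=O(1).
\end{equation}
Let $\chi$ be a character of modulus at most $(\log X)^{1/125}$, let $|t|\le X^2$, and let $w\le X$. Unless $\chi$ is principal and $|t|\le 1$, the Vinogradov--Korobov zero-free region gives
\begin{equation}\label{evk}
\sum_{\exp((\log X)^{3/4})<p\le w}\chi(p)p^{-1+it}=O(1).
\end{equation}
As usual, $\D(f,g;x)^2=\sum_{p\le x}(1-\operatorname{Re}f(p)\overline{g(p)})/p$.

\begin{proposition}[Matomäki and Radziwiłł]\label{pmr}
Let $g$ be a multiplicative function of modulus~$1$, which may depend on~$x$, with $\D(g,1;x)=O(1)$. Let $\chi$ be a fixed character. Let $M$ be the average of $g\chi$ over $(x,2x]$ if $\chi$ is principal, and $M=0$ otherwise. Then
$$
\lim_{U\to\infty}\limsup_{x\to\infty}\frac1x\sum_{x<m\le2x}\Bigl|\frac1U\sum_{m<n\le m+U}g(n)\chi(n)-M\Bigr|^2=0 .
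$$
\end{proposition}

This is a special case of \cite[Theorem~1.7 and Corollary~1.10(ii)]{MR}. Indeed, by \eqref{epit}, \eqref{evk} and the triangle inequality for~$\D$, the minimum of $\D(g\chi,n^{it};x)$ over $|t|\le x$ tends to infinity if $\chi$ is not principal, and is attained at some $t=o(1)$ if it is.

The next result is \cite[Theorem~3.1(ii)]{TT}, which rests on work of Pilatte~\cite{Pi}.

\begin{proposition}[Tao and Teräväinen]\label{ptt}
There is an absolute constant $c>0$ with the following property. Let $1\le\mathcal M\le\log X$, and let $g_1,g_2$ be multiplicative functions bounded by~$1$. Suppose that
$$
\exp\bigl(\D(g_1,\chi(n)n^{it};X^2)^2\bigr)\gg\mathcal M
$$
for all $|t|\le X^2$ and all $\chi$ of modulus at most $(\log X)^{1/125}$. Then, for $x\in[\sqrt X,X]$ outside a set of $dx/x$-measure $O(\mathcal M^{-c}\log X)$, we have
$$
\sum_{\substack{x<n\le 2x\\ n\equiv a\bmod q}}g_1(n+b_1)g_2(n+b_2)\ll\frac{x}{q\mathcal M^{c}}
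$$
whenever $q\le\mathcal M^c$, the integers $a,b_1,b_2$ are $O(\mathcal M^c)$, and $b_1\ne b_2$.
\end{proposition}

\section{Triples of polynomials}\label{spoly}

In this section we prove the density theorem that replaces the box principle.

\subsection{The density theorem}

Write $\ord v$ for the order of vanishing of $v\in\Z[T]$ at $T=0$. A triple $(v_1,v_2,v_3)$ of non-zero polynomials is \textsl{admissible} if
$$
k_1v_1+k_2v_2+k_3v_3=0,\qquad \ord v_1>\ord v_2,
$$
and the lowest non-zero coefficient of $v_2$ is positive.

Let $K\ge1$, and let $H$ be a positive multiple of $K\cdot K!$. Let $\Gamma=\Gamma(K,H)$ be the set of polynomials $u+xT^K$, where $1\le x\le H$ and $u\in\Z[T]$ has degree less than~$K$ and coefficients in $[-K,K]$. Fixing~$u$ defines a \textsl{fibre} of~$\Gamma$, which we identify with $\{1,\ldots,H\}$. A \textsl{cell} is the intersection of a residue class modulo~$K!$ with one of the intervals $((i-1)H/K,iH/K]$, $1\le i\le K$.

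We call $S\subset\{1,\ldots,H\}$ \textsl{thick} if there are $0<\kappa\le H^{0.01}$ and a function $\nu\ge\kappa\one_S$ such that
\begin{align}
&\Bigl|\sum_{x\le H}(\nu(x)-1)e(\theta x)\Bigr|\le H^{4/5}\qquad(\theta\in\R),\label{ethickone}\\
&\text{the average of $\kappa\one_S$ over every cell is at least $0.288$.}\label{ethicktwo}
\end{align}

\begin{theorem}\label{thdens}
There exists~$K$, depending only on $h_1,h_2,h_3$, such that the following holds for every positive multiple~$H$ of $K\cdot K!$. A subset of $\Gamma(K,H)$ which meets every fibre in a thick set contains an admissible triple.
\end{theorem}

\subsection{Functions on a compact group}

Let $\Xi$ be a $\Q$-vector space with the discrete topology, and let $\bG$ be its dual group. Then $\bG$ is compact and connected, and multiplication by a non-zero integer is a measure-preserving automorphism of~$\bG$. For bounded functions on~$\bG$ put
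$$
\Lambda(f_1,f_2,f_3)=\iint\prod_{j=1}^3f_j(g+h_j'g')\,dg\,dg'=\sum_{\xi\in\Xi}\prod_{j=1}^3\widehat{f_j}(k_j\xi).
$$

\begin{lemma}\label{lgroup}
Let $\delta>2/7$. For every $v\in\Z[T]$ let $f_v:\bG\to[0,1]$ be measurable, with $\int f_v\ge\delta$. Then $\Lambda(f_{v_1},f_{v_2},f_{v_3})>0$ for some admissible triple.
\end{lemma}

\begin{proof}
Suppose that $\Lambda$ vanishes on all admissible triples. The functions $\bG\to[0,1]$ of integral at least~$\delta$ form a weakly compact subset of $L^2(\bG)$. If one argument of~$\Lambda$ is fixed, then $\Lambda$ is jointly weakly continuous in the other two on this set. Indeed, only finitely many Fourier coefficients of the fixed function exceed~$\eps$ in modulus, and the others contribute at most~$\eps$ by Parseval's identity.

By \cite[Lemma~5.11]{HS} there is an idempotent ultrafilter on $(\Z[T],+)$ which contains, for every~$i$, the set of non-zero multiples of~$T^i$ with coefficients in $\{0,1\}$. All limits in this proof are weak limits along it. For a word $m_1,\ldots,m_r$ of integers put
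$$
F[m_1,\ldots,m_r]=\lim_{u_1}\cdots\lim_{u_r}f_{m_1u_1+\cdots+m_ru_r}.
$$
Deleting a zero from the word does not change~$F$. Neither does merging two equal adjacent letters into one, because idempotence means that $\lim_u\lim_{u'}\phi(u+u')=\lim_u\phi(u)$.

Put $a=\alpha\beta$, $b=\beta(\alpha+\beta)$, $c=\alpha(\alpha+\beta)$. The vectors $U=(0,a,b)$ and $U'=(c,a,0)$ satisfy $\sum k_jx_j=0$. Consider a matrix whose columns $C_1,\ldots,C_r$ are positive integer multiples of $U$ or~$U'$, the first being a multiple of~$U$. The triple $\sum C_iu_i$ is admissible whenever the $u_i$ are non-zero, have coefficients in $\{0,1\}$ and have increasing orders, provided that some column is a multiple of~$U'$. We take the limits in $u_r,\ldots,u_1$ in turn. Every column has a zero entry, so at each step one argument of~$\Lambda$ is fixed. Hence $\Lambda$ vanishes on the three functions~$F$ given by the rows of the matrix.

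The columns $cU,cU'$ give $\Lambda(F[c^2],F[ca],F[cb])=0$. The integral over~$g$ in the definition of~$\Lambda$ is continuous in~$g'$, so it vanishes at $g'=0$. Thus almost no point lies in the supports of all three functions $F[c^2]$, $F[ca]$, $F[cb]$. (By the support we mean the set where a function is positive.) The union~$S$ of these supports therefore has measure at least $3\delta/2$.

Now let $m\in\{c,a,b\}$. Take the columns $cU,aU,bU$, and insert $mU'$ immediately after~$mU$. We obtain
$$
\Lambda(F[mc],F',F'')=0,\qquad F'=F[ca,a^2,ba],\quad F''=F[cb,ab,b^2].
$$
The supports $S',S''$ of $F',F''$ do not depend on~$m$, and so $\Lambda(\one_S,\one_{S'},\one_{S''})=0$. This says that $\one_{k_1S}*\one_{k_2S'}$ vanishes almost everywhere on $-k_3S''$. By~\eqref{ekneser} we get $3\delta/2+\delta+\delta\le1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thdens}}

Let $S$ be thick, $F=\kappa\one_S$, and $\widehat F(\theta)=\sum_xF(x)e(\theta x)$. We first show that
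\begin{equation}\label{erestr}
\int_0^1|\widehat F(\theta)|^{5/2}d\theta\ll H^{3/2}.
\end{equation}
Suppose that $|\widehat F|\ge\tau H$ at $R$ points $\theta_i$ which are $1/H$-separated modulo~$1$. For suitable $\eps_i$ of modulus~$1$, the Cauchy--Schwarz inequality, \eqref{ethickone} and the large sieve give
$$
(R\tau H)^2\le 2H\sum_{x\le H}\nu(x)\Bigl|\sum_i\eps_ie(\theta_ix)\Bigr|^2\le2H(2HR+R^2H^{4/5}).
$$
For $\tau\ge2H^{-1/10}$ we get $R\le8\tau^{-2}$, so the set where $|\widehat F|\ge\tau H$ has measure $O(\tau^{-2}/H)$. Summing dyadically over $\tau\le2$ bounds this part of the integral by $O(H^{3/2})$. The remaining part is $O(H^{0.45}\sum F^2)=O(H^{1.46})$. This proves~\eqref{erestr}.

Assume that the theorem fails for every~$K$, with some $H=H_K$. Every $u\in\Z[T]$ then gives, for large~$K$, a function $F_u=\kappa\one_S$ on the fibre over~$u$. Adding $x_jT^K$ with $\sum k_jx_j=0$ to an admissible triple $(u_j)$ keeps it admissible when $K$ is large. Therefore
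\begin{equation}\label{enone}
\int_0^1\prod_{j=1}^3\widehat{F_{u_j}}(k_j\theta)\,d\theta=\sum_{x,r}\prod_{j=1}^3F_{u_j}(x+h_j'r)=0 .
\end{equation}
From now on, limits are taken along a non-principal ultrafilter on the set of~$K$.

Let $\Theta$ be the ultrapower of $\R/\Z$. The sequences $\theta_K=a/q+\tau_K/H$, with $a/q$ fixed and $\tau_K$ bounded, form a divisible subgroup containing all the torsion. It has a complement~$\Xi$, which is a $\Q$-vector space. Let $\bG$ be the dual of~$\Xi$. To $\theta=a/q+\tau_K/H+\xi\in\Theta$ we attach the function
$$
e_\theta(t,z,g)=e(t\lim\tau_K)\,e(az/q)\,g(\xi)\qquad\text{on }[0,1]\times\Zh\times\bG .
$$
A finite combination $\Phi=\sum c_\theta e_\theta$ has the lifts $\Phi_K(x)=\sum c_\theta e(\theta_Kx)$. Such combinations are dense in the continuous functions, by the Stone--Weierstrass theorem. Summing geometric series gives
$$
\lim\frac1H\sum_{x\le H}\Phi_K(x)=\int\Phi .
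$$
For any integers $1\le x_K\le H$, the number $\lim\Phi_K(x_K)$ is a value of~$\Phi$. In particular, if $\Phi\ge0$, then $\Phi_K$ is uniformly within $o(1)$ of a non-negative function. For such~$\Phi$, \eqref{ethickone} gives
$$
0\le\lim\frac1H\sum_{x\le H}F_u(x)\Phi_K(x)\le\int\Phi .
$$
By the Riesz and Radon--Nikodym theorems, the limit in the middle equals $\int f_u\Phi$ for all~$\Phi$, where $0\le f_u\le1$. Apply~\eqref{ethicktwo} to non-negative~$\Phi$ independent of~$g$; their lifts are constant on cells up to $o(1)$. We find that $\int_\bG f_u(w,g)\,dg\ge0.288$ for almost every $w\in[0,1]\times\Zh$.

Let $(u_j)$ be admissible. Choose $\Phi^{(j)}$ bounded by~$2$ with $\|f_{u_j}-\Phi^{(j)}\|_1\le\eps$. Every sequence of frequencies defines an element of~$\Theta$, so all exponential sums of $F_{u_j}-\Phi^{(j)}_K$ over $[1,H]$ are at most $(\eps+o(1))H$ in modulus. The bound~\eqref{erestr} holds for bounded functions too. By Hölder's inequality, replacing each $F_{u_j}$ by $\Phi_K^{(j)}\one_{[1,H]}$ changes~\eqref{enone} by $O((\eps+o(1))^{1/2}H^2)$. We evaluate the new sum by geometric series and let $\eps\to0$. The result is
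$$
\int_{\R\times\Zh}\int_{\R\times\Zh}\Lambda\bigl(f_{u_1}(w+h_1'w',\cdot),f_{u_2}(w+h_2'w',\cdot),f_{u_3}(w+h_3'w',\cdot)\bigr)\,dw\,dw'=0,
$$
where $f_u=0$ for $t\notin[0,1]$. The inner integral is non-negative and continuous in~$w'$, so it vanishes at $w'=0$. There are only countably many triples. Hence, for almost every~$w\in[0,1]\times\Zh$, the functions $f_u(w,\cdot)$ contradict Lemma~\ref{lgroup}, since $0.288>2/7$. \qed

\section{Choosing the shifts}\label{sshifts}

We fix $K$ as in Theorem~\ref{thdens}. In the rest of the article $H$ is a multiple of $K\cdot K!$, sufficiently large in terms of~$K$. In this section we turn admissible triples into triples of integers.

\begin{theorem}\label{thshifts}
There exist distinct integers $b_1,\ldots,b_V$ with $V\le\exp((\log H)^2)$, injections $\iota_1,\ldots,\iota_q:\Gamma\to\{1,\ldots,V\}$, increasing affine functions $n_1,\ldots,n_q$, and a residue class $N_0\bmod Q$, with the following properties. The modulus~$Q$ is divisible by all primes up to $HV$ and by all primes dividing a difference $b_i-b_j$, $i\neq j$. Suppose that $N\equiv N_0\bmod Q$ is large and that $S\subset\{1,\ldots,V\}$ satisfies:
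\begin{enumerate}
\item[(a)] for $i\in S$, the part of $N+b_i$ coprime to~$Q$ is square-free, and its number of prime factors does not depend on~$i$;
\item[(b)] $\iota_d^{-1}(S)$ contains an admissible triple for at least $q/2$ values of~$d$.
\end{enumerate}
Then, for some~$d$, the numbers $n_d(N)+h_j$ $(j=1,2,3)$ are integers with the same exponent pattern.
\end{theorem}

\subsection{Many copies of $\Gamma$ on few points}

Let $\mathcal E$ be the set of admissible triples in~$\Gamma$. It is non-empty by Theorem~\ref{thdens}, and $|\mathcal E|\le|\Gamma|^2\ll_KH^2$. For $\deg v\le K$ define the integer $\vartheta(v)=(4H)^Kv(1/4H)$. For a triple in~$\mathcal E$, the polynomial $v_2-v_1$ has positive lowest coefficient and all its coefficients are at most $2H$ in modulus. Hence $\vartheta(v_2-v_1)>0$.

Let $q$ be the product of the first~$m$ odd primes. For $1\le d\le q$ let $a_d\in[0,q)$ be the residue of $d^2$ modulo~$q$, and put
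$$
\iota_d(v)=(v,\ a_d+\vartheta(v)d)\qquad(v\in\Gamma).
$$
Let $V$ be the total number of pairs so obtained; we identify them with $1,\ldots,V$. A monic quadratic polynomial takes $(p+1)/2\le2p/3$ values modulo an odd prime~$p$. Therefore
$$
V\le\sum_{v\in\Gamma}(|\vartheta(v)|+2)(2/3)^mq .
$$
For a suitable $m=O_K(\log H)$ we have $V\le q/(2|\mathcal E|)$ and $q\le\exp((\log H)^2)$.

Choose a triple $E_d\in\mathcal E$ for each~$d$, uniformly and independently. If $S$ satisfies~(b), the probability that no $\iota_d(E_d)$ lies in~$S$ is at most $(1-1/|\mathcal E|)^{q/2}\le e^{-V}$. There are only $2^V$ sets~$S$. So we may fix the~$E_d$ in such a way that \emph{every $S$ satisfying~(b) contains $\iota_d(E_d)$ for some~$d$}.

\subsection{Proof of Theorem~\ref{thshifts}}

For $E_d=(v_1,v_2,v_3)$ put $\rho_d=v_2-v_1$. Let $B$ exceed $HV$, $3q$, $h_3-h_1$ and all the numbers $d\vartheta(\rho_d)$. Call the primes up to~$B$ \textsl{small} and the others \textsl{large}.

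The polynomials $\rho_d/(d\vartheta(\rho_d))$ are distinct, because $\vartheta$ takes the value $1/d$ on them. Let $T_1$ be a high power of~$B!$. Then their values at~$T_1$ are distinct, and the values $v(T_1)$, $v\in\Gamma$, are distinct and non-zero. Also, for each~$E_d$ and each small~$p$, the $p$-adic valuations satisfy
\begin{equation}\label{eval}
\ord_pv_1(T_1)>\ord_pv_2(T_1)=\ord_p\rho_d(T_1).
\end{equation}
With a large integer~$Y$, to be chosen, set
$$
b_{(v,u)}=\alpha\bigl(v(T_1)+Yu\bigr),\qquad r_d=\rho_d(T_1)+Yd\vartheta(\rho_d)>0 .
$$
The $b_i$ are distinct. Those attached to $\iota_d(E_d)$ have the form $b_{d,j}=b_{d,1}+(h_j-h_1)r_d$. Thus, with $n_d=n_d(N)=(N+b_{d,1})/r_d-h_1$, we have
\begin{equation}\label{efactor}
N+b_{d,j}=r_d(n_d+h_j)\qquad(j=1,2,3).
\end{equation}

We require $Y$ and $N$ to be divisible by such a high power of~$B!$ that, at small primes, $r_d$ and $N+b_{(v,u)}$ have the same valuations as $\rho_d(T_1)$ and $\alpha v(T_1)$ respectively. By~\eqref{eval}, $n_d$ is integral at small primes, and the valuations of $n_d+h_j$ at these primes are now fixed.

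A common prime factor of $r_d$ and $r_{d'}$, $d\ne d'$, divides the non-zero integer
$$
\rho_d(T_1)d'\vartheta(\rho_{d'})-\rho_{d'}(T_1)d\vartheta(\rho_d).
$$
For each large prime~$p$ dividing one of these integers, we choose $Y\bmod p$ so that $p$ divides no~$r_d$. This is possible since $p>q$. Then each large prime divides at most one~$r_d$.

Write $\pat(m)=\sum_p[\ord_pm]$, an element of the free abelian group on the symbols $[1],[2],\ldots$, with $[0]=0$. When $n_d$ is an integer, \eqref{efactor} gives
\begin{equation}\label{epat}
\pat(n_d+h_j)=\pat(N+b_{d,j})-\pat(r_d)+\sum_p\bigl([a]+[f]-[a+f]\bigr),
\end{equation}
where $a=\ord_pr_d$ and $f=\ord_p(n_d+h_j)$. Only primes with $a,f>0$ contribute.

For each $d$, each~$j$, each small prime with $a,f>0$, and each $j'\ne j$, take a new large prime~$p'$. Impose $\ord_{p'}r_d=a$ by a congruence on~$Y$. Having done this in all cases, fix~$Y$. Next impose $\ord_{p'}(n_d+h_{j'})=f$ by a congruence on~$N$; the other two numbers $n_d+h_i$ are then prime to~$p'$. At every other large prime dividing~$r_d$, impose a congruence on~$N$ which makes all three numbers $n_d+h_i$ units. All these congruences concern different primes. They make every $n_d$ an integer, and they make the last sum in~\eqref{epat} independent of~$j$.

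Choose a class $N_0\bmod Q$ on which the congruences hold, with $Q$ divisible by $B!\prod_dr_d\prod_{i<j}(b_i-b_j)$. After raising $Q$ to a power, we may assume that the part~$s_i$ of $N+b_i$ composed of primes dividing~$Q$ is constant on the class. Finally, for each~$i$, we prescribe exact divisibility of $N+b_i$ by powers of further new primes, with pattern $\sum_{i'\ne i}\pat(s_{i'})$, and enlarge~$Q$ accordingly. None of these primes divides another $N+b_{i'}$. The parts of the $N+b_i$ composed of primes dividing~$Q$ now all have the same pattern.

If (a) and (b) hold, then $\pat(N+b_i)$ is constant on~$S$, and $S$ contains some $\iota_d(E_d)$. The theorem follows from~\eqref{epat}. \qed

\section{Sieve weights}\label{ssieve}

We keep the data of Theorem~\ref{thshifts} and let $X\to\infty$. Put
\begin{gather*}
\eta=\exp(-4(\log H)^2),\qquad\eta_1=(\log H)^{-4},\qquad\ell=\log\log X,\\
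L=\lceil\ell^A\rceil,\qquad P=e^L,\qquad y=X^{1/\ell^3},\qquad z=X^{0.08},
\end{gather*}
where the constant $A\ge2$ will be chosen in Section~\ref{spairs}. Note that $V\sqrt\eta\le H^{-10}$. The variable~$x$ lies in $[X^{0.99},X]$. We write $\omega(m;u,v)$ for the number of primes in $(u,v]$ that divide~$m$ and do not divide~$Q$.

Implied constants may depend on all the fixed data, except in estimates expressed only in terms of $H$, $\eta$ and $\eta_1$, where they depend at most on~$K$. The letter~$C$ denotes various constants depending only on~$V$, and in particular not on~$A$.

\subsection{Comparison with mean values}

A \textsl{congruence sum of size~$D$} is a function $\psi(n)=\sum_ic_i\one[n\equiv a_i\bmod q_i]$ with $\sum|c_i|\le D$. Its sum over an interval~$I$ is $|I|\,\E\psi+O(D)$. The size of a product is at most the product of the sizes. We write $\psi^\sharp$ for the same sum with $|c_i|$ in place of~$c_i$.

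Suppose that, for some primes $p\le w$, certain residue classes modulo $p^k$ are declared exceptional, where $k=O(1)$, and that the densities of all these classes add up to at most~$\Delta$. A function~$\phi$ has \textsl{type $(w,\Delta)$} if $|\phi|\le1$ and $\phi(n)$ is determined by the set of exceptional classes that contain~$n$.

\begin{lemma}\label{ltrunc}
Let $\phi$ have type $(w,\Delta)$, and let $r\ge30\Delta$ be a positive integer. There are congruence sums $\phi',\phi''$ of size $(3w^{k+1})^r$, involving the same primes as~$\phi$, such that $|\phi-\phi'|\le\phi''$ and $\E\phi''\le e^{-r}$.
\end{lemma}

\begin{proof}
Let $S$ be the set of exceptional classes containing~$n$. View $\phi$ as a function of~$S$, extended by zero to the sets that do not occur. Möbius inversion gives $\phi(S)=\sum_{S'\subset S}c(S')$ with $|c(S')|\le2^{|S'|}$. Let $\phi'$ be the part of this sum with $|S'|<r$, and let $\phi''=3^r\binom{|S|}r$. If $|S|<r$, then $\phi=\phi'$. Otherwise every $S'$ occurring in~$\phi'$ lies in an $r$-element subset of~$S$, whence $|\phi-\phi'|\le\phi''$. Finally $\E\phi''\le(3\Delta)^r/r!\le e^{-r}$.
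\end{proof}

A function is \textsl{simple} if it is a sum of at most $\exp(L^{O(1)})$ functions of type $(P,L^{O(1)})$ with disjoint supports. A function bounded by~$1$ is \textsl{local} if it is determined by $n\bmod Q$ and by which of the $n+b_i$ are divisible by which $p$ and~$p^2$, for $p\le P$. Local functions are simple.

\begin{lemma}\label{lcompare}
Let $\phi_1$ be simple. Let $\phi_2$ have type $(y,O(\ell))$ and involve only primes greater than~$P$. Let $\psi$ be a congruence sum of size $X^{0.97}$, involving only primes greater than~$y$, with $\E\psi^\sharp\le(\log X)^{O(1)}$. Then, for every interval~$I$,
$$
\sum_{n\in I}\phi_1\phi_2\psi(n)=|I|\,\E\phi_1\,\E(\phi_2\psi)+O\Bigl(\frac{|I|\,\E|\phi_1|}{\log X}+|I|e^{-\sqrt{\log X}}+X^{0.98}\Bigr).
$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{ltrunc} to the pieces of $\phi_1$ and of $|\phi_1|$ with $r=\lceil(\log X)^{2/3}\rceil$, and to $\phi_2$ with $r=\lceil\ell^2\rceil$. All the resulting congruence sums have size $X^{o(1)}$, and
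$$
|\phi_1\phi_2\psi-\phi_1'\phi_2'\psi|\le\bigl(|\phi_1|'+|\phi_1|''\bigr)\phi_2''\psi^\sharp+\phi_1''(1+\phi_2'')\psi^\sharp .
$$
Both $\phi_1'\phi_2'\psi$ and the right-hand side are congruence sums of size $X^{0.98}$. Their mean values factor over the three ranges of primes. Since $\E\phi_2''\le e^{-\ell^2}$, while $\E\phi_1''$ and $\E|\phi_1|''$ are at most $\exp(-(\log X)^{3/5})$, the lemma follows.
\end{proof}

\subsection{Equalizing the small prime factors}

Let $m_\flat$ be the product of the primes in $(y,X^\eta]$ dividing~$m$, and let $D=X^{\sqrt\eta}$. Fix a smooth function $\varpi:\R\to[0,1]$, supported in $[-1,1]$ and equal to~$1$ on $[-1/2,1/2]$. Put $\Psi(m)=\varpi(\log m_\flat/\log D)$. By Markov's inequality, $1-\Psi$ has mean $O(\sqrt\eta)$, both on~$\Zh$ and on $(x,2x]$.

Let $\lambda^\pm$ be the weights~\eqref{efund} of level~$D$ for the primes in $(y,X^\eta]$. Define
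\begin{align*}
w_j(m)&=\Psi(m)\,\one[\omega(m;P,X^\eta)=j],\\
w_j^\pm(m)&=\sum_{d\mid m_\flat}\Psi(d)\,\one[\omega(m;P,y)+\omega(d)=j]\sum_{d'\mid m_\flat/d}\lambda_{d'}^\pm .
\end{align*}
These functions depend only on the primes greater than~$P$ dividing~$m$. We have $w_j^-\le w_j\le w_j^+$ and $|w_j^\pm(m)|\le3^{\omega(m_\flat)}$. Separating the values of $\omega(d)$, we write $w_j^\pm$ as a sum of $O(\ell^3)$ products $\phi_2\psi$ as in Lemma~\ref{lcompare}, with $\psi$ of size~$D^2$.

On~$\Zh$, the count $\omega(m;P,y)$ is a sum of independent Bernoulli variables, with mean and variance $\ell+O(\log\ell)$. It is independent of~$m_\flat$, and $\E\omega(m_\flat)\ll\log\ell$. So~\eqref{efund} and the local limit theorem give
\begin{equation}\label{emean}
\E w_j^\pm\ll\ell^{-1/2}\ \text{ for all }j,\qquad \E w_j^\pm=(1+o(1))\mu^\pm\ \text{ for }|j-\ell|\le\ell^{1/3},
\end{equation}
where $\mu^\pm=(2\pi\ell)^{-1/2}(1+O(e^{-1/\sqrt\eta}))\,\E\Psi$ does not depend on~$j$. In particular $\mu^\pm\asymp\ell^{-1/2}$ and $\mu^-/\mu^+\ge1-\eta$.

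\begin{lemma}\label{lindep}
Consider at most $1200V$ linear forms with integer coefficients of size $\exp(L^{O(1)})$, whose leading coefficients are non-zero and have no prime factor greater than~$P$. Attach a function $w_j^\pm$ to each form. The mean value of the product is $O(\ell^C)$, and so is that of its square. If the forms are divided into groups, and forms from different groups have different roots, then the mean value factors over the groups with error $O(P^{-1/5})$.
\end{lemma}

\begin{proof}
A prime $p>P$ divides each form with probability $1/p$. The first assertion follows from $|w_j^\pm|\le3^{\omega(m_\flat)}$ and $\prod_{y<p\le X}(1+C/p)\ll\ell^{3C}$. For the second, look at the joint law of the events that $p$ divides the various forms. It differs from the product of its marginals on the groups by $O(p^{-2})$ in total variation, unless $p$ divides the determinant of two forms from different groups. There are $L^{O(1)}$ such primes, and for each the difference is $O(1/P)$. The total is $O(P^{-1/2})$, and the Cauchy--Schwarz inequality completes the proof.
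\end{proof}

Put $t_0=\lfloor\ell\rfloor$. We write $w(m)$ and $w^\pm(m)$ for $w_j(m)$ and $w_j^\pm(m)$ with $j=t_0-\omega(m;1,P)$. Thus
$$
w(m)=\Psi(m)\,\one[\omega(m;1,X^\eta)=t_0].
$$

\begin{proposition}\label{pweights}
Let $\phi$ be local. Let $\psi$ be a congruence sum of size $X^{0.965}$, involving only primes greater than~$X^\eta$, with $\E\psi^\sharp=O(1)$. For any $\mathcal I\subset\{1,\ldots,V\}$, and any choice of a sign for each $i\in\mathcal I$,
$$
\frac Qx\sum_{\substack{x<n\le2x\\ n\equiv N_0\bmod Q}}\phi(n)\psi(n)\prod_{i\in\mathcal I}w^\pm(n+b_i)=\bigl(\E(\phi\mid n\equiv N_0\bmod Q)\,\E\psi+o(1)\bigr)\prod_{i\in\mathcal I}\mu^\pm .
$$
\end{proposition}

\begin{proof}
Split the sum according to the numbers $j_i=t_0-\omega(n+b_i;1,P)\in[0,t_0]$, which are locally determined. Expand the weights and apply Lemmas~\ref{lcompare} and~\ref{lindep}. The size condition holds because $2V\sqrt\eta<0.005$. Outside a set of measure $o(1)$, all the $j_i$ are within $\ell^{1/3}$ of~$\ell$. We conclude by~\eqref{emean}.
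\end{proof}

Our basic weighted average is
$$
\langle f\rangle_x=\frac Q{x(\mu^+)^V}\sum_{\substack{x<n\le2x\\ n\equiv N_0\bmod Q}}f(n)\prod_{i=1}^Vw^+(n+b_i).
$$
The weight is non-negative and $\langle1\rangle_x=1+o(1)$. The same two lemmas give
\begin{equation}\label{esecond}
\sum_{x<n\le2x}\prod_{i=1}^Vw^+(n+b_i)^2\ll x\ell^C .
\end{equation}

\subsection{The large prime factors}

Let $t_1=\lfloor\log(\eta_1/\eta)\rfloor$, and define
\begin{align*}
G_1(m)&=\one[\omega(m;X^\eta,X^{\eta_1})=t_1],\\
G(m)&=G_1(m)\,\one[\omega(m;X^{\eta_1},z)=0,\ \omega(m;z,\infty)=2].
\end{align*}
The count in~$G_1$ is asymptotically Poisson with mean $\log(\eta_1/\eta)$, so $\E G_1\asymp1/\log H$. Let $\nu_2(m)=\sum_{d\mid m}\lambda_d^+$, now with the weights~\eqref{elin} of level $z^3=X^{0.24}$ for the primes in $(X^{\eta_1},z]$. Put $\nu=G_1\nu_2$ and $\bar\nu=\E\nu$. Then $G\le\nu$, and Mertens' theorem gives
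\begin{equation}\label{enubar}
(\log H)^{-6}\le\bar\nu\le\Bigl(\frac{25}3+o(1)\Bigr)e^\gamma\eta_1\E G_1,\qquad\E\nu_2^4\le(\log H)^{O(1)} .
\end{equation}

\begin{proposition}\label{pfour}
Let $1\le r\le4$, and let $i_1,\ldots,i_r$ be indices, not necessarily distinct. If the index~$i$ occurs $r_i$ times, then
$$
\Bigl\langle\prod_{k=1}^r\nu(n+b_{i_k})\Bigr\rangle_x=\prod_i\E\nu^{r_i}+O(H^{-5}).
$$
\end{proposition}

\begin{proof}
The product~$\phi$ of the factors~$G_1$ has type $(X^{\eta_1},17(\log H)^2)$, with classes to prime moduli. Lemma~\ref{ltrunc}, with truncation point $\lceil(\log H)^3\rceil$, gives $\phi',\phi''$ of size $X^{O(1/\log H)}$ with $\E\phi''\le H^{-6}$. The product of the factors~$\nu_2$ is a non-negative congruence sum of size $X^{0.96}$. Apply Proposition~\ref{pweights} to its products with $\phi'$ and~$\phi''$. On~$\Zh$, the sets of primes greater than~$X^\eta$ that divide different $n+b_i$ are independent up to $o(1)$ in total variation, which gives the stated main term.
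\end{proof}

\begin{proposition}\label{pone}
There is a continuous function $\delta:[0.98,1.01]\to[0,1]$ such that, uniformly for $\xi$ in this interval and $\theta=O(\ell^{-1/2})$,
\begin{equation}\label{eone}
\sum_{X^\xi<n\le2X^\xi}e\bigl(\theta\omega(n;1,X^\eta)\bigr)\Psi(n)\bigl(G(n)-\delta(\xi)\bigr)=o(X^\xi).
\end{equation}
For $0.99\le\xi\le1$ and large~$X$ we have $\delta(\xi)\ge0.29\,\bar\nu$.
\end{proposition}

\begin{proof}
Put $x=X^\xi$; we may assume that $\xi$ converges as $X\to\infty$. We claim that, for $i=0,1$, the average of $e(\theta\omega(n;1,X^\eta))\Psi(n) G(n)^i$ over $(x,2x]$ is
$$
\E\,e(\theta\omega(n;1,y))\cdot m_i(\xi)+o(1),
$$
where $m_i$ is continuous and independent of~$\theta$.

Since $\omega(n;y,X^\eta)$ has average $O(\log\ell)$, we may replace $X^\eta$ by~$y$ in the exponential. Apart from $O(\eps x)$ integers, $n=pm$ with $p>X^\eps$ greater than all prime factors of~$m$. Sum over~$p$ by the prime number theorem; this gives $m$ the weight $1/(m\log(x/m))$. The weights $1/m$ are proportional to the law of the $X^2$-smooth part of a random element of~$\Zh$, with normalizing factor $(2e^\gamma+o(1))\log X$. Under this law the numbers $\log p'/\log X$, $p'\mid m$, converge, together with their sum, to a Poisson process of intensity $du/u$ on $(0,2]$. Apart from the exponential, the summand is a bounded and almost everywhere continuous function of this process and of~$\xi$. The $y$-smooth part of~$m$ determines the exponential, is independent of the other prime factors, and contributes $o(1)$ to $\log m/\log X$ in probability. Letting $\eps\to0$ proves the claim. So~\eqref{eone} holds with $\delta=m_1/m_0$.

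For the lower bound, count the integers $n=mp_1p_2$ with $z<p_1<p_2$, where $m\le X^{0.001}$ is $X^{\eta_1}$-smooth and $G_1(m)=1$. For a given~$m$ their number is
$$
\frac{x/m}{\log(x/m)}\Bigl(\log\Bigl(\frac{\log(x/m)}{\log z}-1\Bigr)+o(1)\Bigr)\ge\frac{2.43\,x}{m\log X},
$$
because $\log(0.989/0.08-1)>2.43$. By Mertens' theorem and Markov's inequality,
$$
\sum_m\frac1m=(e^\gamma+o(1))\,\eta_1\log X\,\bigl(\E G_1-O(\eta_1)\bigr).
$$
Inserting the factor~$\Psi$ changes the average by $O(\sqrt\eta)$. Hence $\delta\ge m_1\ge2.42\,e^\gamma\eta_1\E G_1$ for large~$H$. Since $2.42\cdot3/25>0.29$, the result follows from~\eqref{enubar}.
\end{proof}

\section{Removing all but two weights}\label{sremove}

In this section we show that, in a correlation of two arbitrary functions of the large prime factors, the weights at the remaining shifts may be replaced by their mean values. The two distinguished indices are called $1$ and~$2$.

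\begin{theorem}\label{thremove}
There is a set $\cG\subset\Zh$ of measure $1-o(1)$, with local indicator function, such that the following holds. Let $\phi$ be local and supported on~$\cG$. Let $F_1,F_2$ be bounded by~$1$ and depend only on the set of primes greater than~$P$ dividing their argument. For any $j_3,\ldots,j_V$ put
$$
Z(n)=\prod_{i=3}^Vw_{j_i}^+(n+b_i)-\prod_{i=3}^V\E w_{j_i}^+ .
$$
Then
$$
\Sigma:=\sum_{x<n\le2x}\phi(n)F_1(n+b_1)F_2(n+b_2)Z(n)\ll x\ell^CL^{-1/200}.
$$
\end{theorem}

After a translation, and an exchange of the two indices if necessary, we may assume that $b_1=0$ and $b_2=h>0$, and that $n$ runs over an interval $I\subset[x/2,3x]$. Let $\cP$ be the set of primes $p\le P$ not dividing~$Q$, and write $\omega_\cP(m)=\omega(m;1,P)$.

We first find many pairs of divisors of $n$ and $n+h$ with ratio about~$L$. They allow us to bound $\Sigma$ by quadratic forms on short intervals, which we then estimate by computing a trace of bounded order.

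\subsection{Divisors with a prescribed ratio}

A \textsl{splitting} of~$n$ is a pair $(s,c)$ of square-free integers composed of primes of~$\cP$, such that $s$ has a prime factor greater than~$L$ and
$$
s\mid n,\quad c\mid n+h,\quad Lc\le s\le2Lc,\quad \omega_\cP(n/s),\ \omega_\cP(c)\le0.51\log L .
$$
Put $R=\lfloor L^{0.38}\rfloor$. Let $\cG$ be the set of~$n$ that have at least $R$ splittings and satisfy $\omega_\cP(n),\omega_\cP(n+h)\le1.1\log L$.

\begin{lemma}\label{lsplit}
The set~$\cG$ has measure $1-o(1)$.
\end{lemma}

\begin{proof}
Let $n\in\Zh$ be random. Fix $\eps>0$, then a large constant $B=B(\eps)$, then a large integer~$k$. Put $L_i=(4B)^{i-k}L$ for $0\le i\le k$. Let $\mathcal A_i$ and $\mathcal B_i$ be the sets of primes of~$\cP$ up to $e^{L_i}$ dividing $n$ and $n+h$ respectively. Let $s$ and~$c$ be the products of uniformly random subsets of $\mathcal A_i$ and~$\mathcal B_i$. The law~$\mu_i$ of $\log(s/c)$ has characteristic function of modulus
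$$
|\widehat{\mu_i}(\theta)|=\prod_{p\in\mathcal A_i\cup\mathcal B_i}\bigl|\cos(\tfrac12\theta\log p)\bigr| .
$$
Let $\mathcal E_i$ be the event that $|\mathcal A_i|$ and $|\mathcal B_i|$ are within $(\log L)^{2/3}$ of $\log L$, and that
$$
\sum_{p\in\mathcal A_i\cup\mathcal B_i}\log p\le BL_i,\qquad\int_{-1}^1|\widehat{\mu_i}(\theta)|^2d\theta\le\frac B{L_i}.
$$
We claim that $\mathcal E_i$ has probability at least $1-\eps$. Only the last condition needs more than the inequalities of Chebyshev and Markov. Apply Chernoff's inequality at the points $\theta=e^j/L_i$. With probability at least $1-\eps/4$, for every $\theta\in[1/L_i,1]$ the set $\mathcal A_i\cup\mathcal B_i$ contains at least $1.8\log(\theta L_i)-O_\eps(1)$ primes greater than $e^{1/\theta}$. In that case, since $1.8\log2>1.2$,
$$
|\widehat{\mu_i}(\theta)|^2\ll_\eps(\theta L_i)^{-1.2}\prod_{p\in\mathcal A_i\cup\mathcal B_i,\ p>e^{1/\theta}}\bigl(1+\cos(\theta\log p)\bigr).
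$$
The product has expectation $O(1)$ by~\eqref{epit}. Integration and Markov's inequality prove the claim.

Suppose that $\mathcal E_i$ holds, where $i<k$. Let $\mu_i'$ be the part of~$\mu_i$ coming from pairs with $\omega(s),\omega(c)$ within $(\log L)^{2/3}$ of $\frac12\log L$. It has mass at least~$1/2$. Cut $\R$ into intervals~$J$ of length $1/10$. Only $O(BL_i)$ of them carry mass, and Fejér's kernel gives $\sum_J\mu_i(J)^2\ll B/L_i$. By the Cauchy--Schwarz inequality, there are $\gg_BL_i$ intervals with $\mu_i'(J)\gg_B1/L_i$.

Call step~$i$ \textsl{successful} if $n$ and $n+h$ each have exactly one prime factor in $(e^{L_i},e^{L_{i+1}}]$, say $p$ and~$p'$, and $\log(p/p')+J\subset[\log L,\log2L]$ for one of these intervals. For each~$p'$ with $2BL_i\le\log p'\le2.5BL_i$, the prime number theorem shows that the suitable~$p$ have reciprocal sum $\gg_B1$. So, given the primes up to~$e^{L_i}$, success has probability at least some $c(B)>0$.

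The probability that fewer than $k/2$ of $\mathcal E_0,\ldots,\mathcal E_{k-1}$ hold is at most $2\eps$. Hence some step is successful, except with probability at most $2\eps+(1-c(B))^{k/2}\le3\eps$. A success yields $L^{\log4-1-o(1)}>R$ pairs $(sp,cp')$. With probability $1-o(1)$, both $n$ and $n+h$ have $(1+o(1))\log L$ prime factors in~$\cP$, counted with multiplicity. These pairs are then splittings, and $n\in\cG$.
\end{proof}

For each $n\in\cG$ we \textsl{mark} its first $R$ splittings in lexicographic order. The marked splittings are locally determined.

\subsection{Reduction to short intervals}

Let $\mathcal S(u,c)$ be the set of~$s$ such that $(s,c)$ is a marked splitting of~$su$. These~$s$ satisfy $su\equiv-h\bmod c$, and $(h,c)=1$. So they are prime to~$c$ and lie in a single class modulo~$c$. With $a(n)=\phi(n)Z(n)\one_I(n)$ we have
$$
\Sigma=\frac1R\sum_{u,c}F_1(u)\sum_{s\in\mathcal S(u,c)}a(su)F_2(su+h).
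$$
The pairs $(u,c)$ that contribute have $u\le3x/(Lc)$ and $\omega_\cP(u),\omega_\cP(c)\le0.51\log L$; in particular $c=X^{o(1)}$. By the standard upper bound for sums of non-negative multiplicative functions, their number is at most
$$
4^{0.51\log L}\sum_c2^{-\omega_\cP(c)}\sum_{u\le3x/(Lc)}2^{-\omega_\cP(u)}\ll L^{0.71}\cdot L^{1/2}\cdot\frac xL\,L^{-1/2}=xL^{-0.29}.
$$
Put $\sigma(u,c)=\max\{|\mathcal S(u,c)|,L^{0.67}\}$. The sum of $\sigma(u,c)$ over these pairs is $O(xR)$, because $su\le6x$ and each integer has at most $R$ marked splittings. Hence
\begin{equation}\label{ecs}
|\Sigma|^2\ll\frac xR\sum_{u,c}\frac1{\sigma(u,c)}\Bigl|\sum_{s\in\mathcal S(u,c)}a(su)F_2(su+h)\Bigr|^2 .
\end{equation}
As in~\eqref{esecond}, $\sum_{n\in I}Z(n)^2\ll x\ell^C$. So the diagonal terms contribute $O(x^2\ell^CL^{-0.67})$ to the right-hand side.

For distinct $s,s'\in\mathcal S(u,c)$, we call $(u,c,s,s')$ a \textsl{link} from $M$ to~$M'$, where
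$$
M=\frac{s'(su+h)}c,\qquad M'=\frac{s(s'u+h)}c,\qquad M-M'=\frac{h(s'-s)}c .
$$
Thus $0<|M-M'|\le J$, where now $J=hL$. The link has \textsl{mass} $1/\sigma(u,c)$ and \textsl{value} $a(su)\overline{a(s'u)}$. Since $F_2$ ignores primes up to~$P$, the off-diagonal part of the sum in~\eqref{ecs} is
$$
\Sigma'=\sum_{\text{links}}\text{mass}\cdot\text{value}\cdot F_2(M)\overline{F_2(M')} .
$$
Links of non-zero value have $Lx/2\le M,M'\le7Lx$.

Let $\deg M$ be the larger of $R/L$ and the total mass of the links leaving~$M$. The links with given $(u,c,s)$ have total mass at most~$1$, and $su\le M/L$. Hence
\begin{equation}\label{edeg}
\sum_{M\le8Lx}\deg M\ll xR .
\end{equation}
Each end of a link has at most $3\log L$ prime factors in~$\cP$. A link leaving~$M$ is determined by $M'$, by $s'\mid M$ and by $s\mid M'$. Therefore $\deg M\le2J\cdot4^{3\log L}\le L^6$. We call the mass of a link divided by $\deg M$ its \textsl{probability}. The probabilities of the links leaving~$M$ add up to at most~$1$, and each is at most
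\begin{equation}\label{eprob}
L^{-0.67}\cdot L/R\ll L^{-0.05}.
\end{equation}

For $1\le m\le7Lx$, define a Hermitian matrix indexed by $M,M'\in[m,m+2J)$:
$$
B_m(M,M')=\frac J{2J-|M-M'|}\sum_{\text{links }M\to M'}\frac{\text{mass}\cdot\text{value}}{\sqrt{\deg M\deg M'}} .
$$
A link lies in exactly $2J-|M-M'|$ of these intervals. So
$$
|\Sigma'|\le\frac1J\sum_m\|B_m\|\sum_{m\le M<m+2J}\deg M .
$$
We have $\|B_m\|\le L^{-0.01}+L^6\tr B_m^{600}$. With~\eqref{edeg} this gives
\begin{equation}\label{eoff}
\Sigma'\ll xRL^{-0.01}+L^{12}\sum_m\tr B_m^{600}.
\end{equation}

\subsection{Proof of Theorem~\ref{thremove}}

By \eqref{ecs} and \eqref{eoff}, it suffices to show that
\begin{equation}\label{etrace}
\sum_m\tr B_m^{600}\ll x\ell^CL^{-13}.
\end{equation}
The trace is a sum over closed walks of $600$ links. Suppose that the $i$-th link is $(u_i,c_i,s_i,s_i')$ and leads from $m+o_i$ to $m+o_{i+1}$. We call the list of all $(o_i,c_i,s_i,s_i')$ the \textsl{shape} of the walk. There are $\exp(L^{O(1)})$ shapes. For a given shape, the $u_i$ are linear functions of~$m$, and the contribution to the trace is
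$$
\phi_1(m)\,\one_{I'}(m)\prod_{i=1}^{600}Z(s_iu_i)Z(s_i'u_i).
$$
Here $I'$ is an interval, $\phi_1(m)=0$ if the walk does not exist, and otherwise $|\phi_1(m)|$ is at most the product of the probabilities of its links. In particular
\begin{equation}\label{eallshapes}
\sum_{\text{shapes}}|\phi_1(m)|\le2J .
\end{equation}

The function $\phi_1$ is simple. To see this, record for each $M\in[m-J,m+3J)$ the set of primes of~$\cP$ dividing~$M$ if it has at most $3\log L$ elements, and otherwise record only that it has more. There are $\exp(L^{O(1)})$ possible records. Each leaves $L^{O(1)}$ candidates $(u,c,s,s')$ for the links leaving $[m,m+2J)$, with $u$ a linear function of~$m$ with denominator~$ss'$. Whether a candidate is a link, its mass, and the values of~$\phi$ at $su$ and $s'u$ are determined by the integrality of~$u$ and by the local data of the numbers $s''u$, where $s''\equiv s\bmod c$ and $Lc\le s''\le2Lc$. At the $L^{O(1)}$ primes up to~$P$ dividing $Q$ or one of these $c,s''$, we declare all classes exceptional. At any other prime~$p\le P$ the relevant classes have total density $L^{O(1)}/p$. So the restriction of~$\phi_1$ to each record has type $(P,L^{O(1)})$.

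The weights in~$Z$ ignore primes up to~$P$. Thus the arguments $s_iu_i+b_j$ and $s_i'u_i+b_j$, for $j\ge3$, may be replaced by the integral linear forms
\begin{equation}\label{eforms}
c_i(m+o_i)+(b_j-h)s_i',\qquad c_i(m+o_{i+1})+(b_j-h)s_i .
\end{equation}
There are fewer than $1200V$ forms, and $D^{2400V}\le X^{0.97}$. We may therefore apply Lemma~\ref{lcompare} to each shape. Let $\mathcal Z$ denote the mean value of the product of the factors~$Z$, written in terms of the forms~\eqref{eforms}. Using~\eqref{eallshapes} for the error terms, we get
\begin{equation}\label{eshapes}
\sum_m\tr B_m^{600}\ll Lx\sum_{\text{shapes}}|\mathcal Z|\,\E|\phi_1|+\frac{xL^{O(1)}}{\log X}.
\end{equation}
By Lemma~\ref{lindep}, $\mathcal Z\ll\ell^C$ for every shape.

Recall that every prime dividing a difference of the~$b_j$ divides~$Q$. The forms belonging to one link have distinct roots: a coincidence between the two families in~\eqref{eforms} would give $b_js_i'=b_{j'}s_i$, hence $s_i=s_i'$. Join two of the indices $1,\ldots,600$ if their links have forms with a common root. If some index~$i$ is isolated, Lemma~\ref{lindep} lets us separate the factor $Z(s_iu_i)$, whose mean is $O(P^{-1/5})$. Then $\mathcal Z\ll P^{-1/6}$, and such shapes are negligible in~\eqref{eshapes}.

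In any other shape there are at most $300$ connected components. So at least $300$ links are \textsl{bound}, meaning that an earlier link lies in the same component. The roots of~\eqref{eforms} have exact denominator~$c_i$. Joined links therefore satisfy $c_i=c_{i'}$ and
$$
(b_j-h)s_i\equiv(b_{j'}-h)s_{i'}\bmod c_i
$$
for some $j,j'\ge3$. Consequently the earlier links leave only $O(1)$ possibilities for the pair $(c,\ s\bmod c)$ of a bound link.

Fix such a pair and the starting point~$M$. The number~$s'$ divides~$M$ and lies in a fixed reduced class modulo~$c$ and in $[Lc,2Lc]$. Two different such numbers differ by $kc$ with $0<|k|\le L$, so they share no prime factor greater than~$L$. Each of them has such a factor in~$\cP$. Hence there are at most $3\log L$ choices for~$s'$. Now $su=cM/s'-h$ is determined, and the same argument leaves $O(\log L)$ choices for~$s$. By~\eqref{eprob}, the total probability of the choices for a bound link is $O(L^{-0.05}(\log L)^2)$. For any other link it is at most~$1$.

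We sum over the starting point, over the set of bound indices, and over the links in order. For every~$m$, the shapes with no isolated index satisfy
$$
\sum|\phi_1(m)|\ll L\bigl(L^{-0.05}(\log L)^2\bigr)^{300}\ll\ell L^{-14}.
$$
Substituting this in~\eqref{eshapes} gives~\eqref{etrace}. \qed

\section{Pair correlations}\label{spairs}

We write $\mathbb A$ for the average over $x\in[X^{0.99},X]$ with respect to $dx/x$, and $\delta_x=\delta(\log x/\log X)$, with $\delta$ as in Proposition~\ref{pone}.

\begin{theorem}\label{thpairs}
If $A$ is large enough in terms of~$V$, then for $i\ne j$ we have
$$
\Bigl|\mathbb A\bigl\langle(G(n+b_i)-\delta_x)(G(n+b_j)-\delta_x)\bigr\rangle_x\Bigr|\le2\eta+o(1).
$$
\end{theorem}

We begin with a lemma on stationary processes.

\begin{lemma}\label{lentropy}
Let $(Y_k,Y_k')_{k\in\Z}$ be uniformly bounded complex random variables, and let $N$ be a random element of~$\Zh$. Suppose that their joint law is unchanged when $k$ and $N$ are both increased by~$1$. Let $h\ge1$ be an integer and $\eps>0$. Then the primes with
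$$
\bigl|\E\,(p\one_{p\mid N}-1)Y_0Y_{ph}'\bigr|>\eps
$$
have a convergent sum of reciprocals.
\end{lemma}

\begin{proof}
By stationarity $N$ is uniformly distributed. After rounding, we may assume that the variables take finitely many values. Let $N_j=(N\bmod p)_{p\le2^j}$, let $\mathbf Y_m=(Y_k,Y_k')_{0\le k<m}$, and let $\mathcal H(m,j)$ be the conditional entropy of $\mathbf Y_m$ given~$N_j$, divided by~$m$. Stationarity and subadditivity give $\mathcal H(2m,j)\le\mathcal H(m,j)$.

Put $m_j=(h+1)2^j$. For $2^{j-1}<p\le2^j$, let $I_p$ be the mutual information of $\mathbf Y_{m_j}$ and $N\bmod p$. The residues are independent, so
$$
\sum_{2^{j-1}<p\le2^j}I_p\le m_j\bigl(\mathcal H(m_j,j-1)-\mathcal H(m_j,j)\bigr)\le m_j\bigl(\mathcal H(m_j,j-1)-\mathcal H(m_{j+1},j)\bigr).
$$
Dividing by $m_j$ and summing, we obtain $\sum_pI_p/p<\infty$.

Let $k\in[0,p)$ be defined by $p\mid N+k$. Then $\E Y_kY'_{k+ph}=\E\,p\one_{p\mid N}Y_0Y'_{ph}$. If $k$ were uniform and independent of the process, the left-hand side would be $\E Y_0Y'_{ph}$. By Pinsker's inequality the difference is $O(\sqrt{I_p})$.
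\end{proof}

For $|\theta|\le1/2$ put $f_\theta(m)=e(\theta\omega(m;1,X^\eta))\Psi(m)(G(m)-\delta_x)$, and let
$$
\mathcal C(\theta_1,\theta_2)=\mathbb A\,\frac1x\sum_{\substack{x<n\le2x\\ n\equiv N_0\bmod Q}}f_{\theta_1}(n+b_1)f_{\theta_2}(n+b_2).
$$

\begin{proposition}\label{ptwo}
We have $\iint|\mathcal C(\theta_1,\theta_2)|\,d\theta_1d\theta_2=o(1/\ell)$.
\end{proposition}

\begin{proof}
Expand $\varpi$ as a Fourier integral in a variable~$\tau$, and detect the three counts in~$G$ by integrals over $\R/\Z$. This expresses $f_\theta$ as an integral, against a measure of bounded total variation, of multiplicative functions~$g$ of modulus~$1$. These functions do not depend on~$x$, and they satisfy
$$
g(p)=e(\theta)\quad(p\le y,\ p\nmid Q),\qquad\D(g,1;X^2)^2\ll1+\theta^2\ell+\tau^2 .
$$
By \eqref{epit} and \eqref{evk}, the primes in $(\exp((\log X)^{3/4}),y]$ alone give
$$
\D(g,\chi(n)n^{it};X^2)^2\ge\tfrac15\ell\min\{1,1-\cos2\pi\theta\}-O(1)\ge\tfrac12\theta^2\ell-O(1)
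$$
for all $\chi$ and~$t$ allowed in Proposition~\ref{ptt}. Apply that proposition with $\mathcal M=\exp(\frac12\ell\max\theta_i^2)$, or the trivial bound if $\mathcal M$ is bounded. It follows that, for some $c'>0$,
$$
\mathcal C(\theta_1,\theta_2)\ll\exp\bigl(-c'\ell(\theta_1^2+\theta_2^2)\bigr).
$$
By dominated convergence, it remains to prove that $\mathcal C(\theta_1,\theta_2)\to0$ when $\theta_1\sqrt\ell$ and $\theta_2\sqrt\ell$ are fixed.

After a translation, and an exchange of indices if necessary, let $b_1=0$ and $b_2=h>0$. At a cost of $o(1)$ we replace $\delta_x$ in $f_\theta(m)$ by $\delta(\log m/\log X)$. Then
\begin{equation}\label{estable}
f_{\theta_i}(km)=f_{\theta_i}(m)+o(1)\qquad\text{for each fixed }k\ge1.
\end{equation}
Choose $n\in[X^{0.99},X]$ with probability proportional to $1/n$. Any sequence of values of~$X$ has a subsequence along which the joint law of
$$
N=n\in\Zh,\qquad Y_k=\one[n+k\equiv N_0\bmod Q]\,f_{\theta_1}(n+k),\qquad Y_k'=f_{\theta_2}(n+k)
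$$
converges. The limit satisfies the hypothesis of Lemma~\ref{lentropy}, and $\mathcal C(\theta_1,\theta_2)$ tends to $\E Y_0Y_h'$. For $p\equiv1\bmod Q$, the substitution $n\mapsto pn$ and~\eqref{estable} give $\E Y_0Y_h'=\E\,p\one_{p\mid N}Y_0Y_{ph}'$. By the lemma, $\E Y_0Y_h'$ is the limit of the averages of $\E Y_0Y'_{ph}$ over the primes $p\equiv1\bmod Q$, weighted by $1/p$.

We claim that the spectral measure of $(Y_k')$ has no rational atom. It is enough to show that the sum of $f_{\theta_2}$ over a fixed residue class in $(n,n+U]$, divided by~$U$, tends to~$0$ in mean square as $X\to\infty$ and then $U\to\infty$. By~\eqref{estable} we may divide out the common factor of the class and its modulus, and then expand in characters~$\chi$. Apply Proposition~\ref{pmr} to each~$g$ and integrate. The non-principal characters contribute nothing. The principal character contributes the long average of $f_{\theta_2}\chi$, which is $o(1)$ by Möbius inversion, \eqref{estable} and~\eqref{eone}. This proves the claim.

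Thus $\E Y_0Y'_{ph}=\int e(ph\theta)\,d\rho(\theta)$ for a finite complex measure~$\rho$ without rational atoms. For irrational~$\theta$, the averages of $e(ph\theta)$ over $p\equiv1\bmod Q$ tend to~$0$ by Vinogradov's theorem. Hence $\E Y_0Y_h'=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thpairs}]
Let the indices be $1$ and~$2$. We have $0\le w^+-w\le w^+-w^-$. By Proposition~\ref{pweights}, replacing $w^+$ by~$w$ at these two indices changes the weighted average by at most $2\eta+o(1)$. At a further cost of $o(1)$, we restrict to the~$n$ that lie in the set~$\cG$ of Theorem~\ref{thremove} and satisfy $\omega(n+b_i;1,P)\le\ell^{1/4}$ for all~$i$.

Split the sum according to the numbers $j_i=t_0-\omega(n+b_i;1,P)$, and apply Theorem~\ref{thremove} with $F_i=w_{j_i}(G-\delta_x)$. After normalization the total error is $O(\ell^{C+2V}L^{-1/200})$, which is $o(1)$ if $A>200(C+2V)$. By~\eqref{emean}, the weights at the other indices have been replaced by $(1+o(1))(\mu^+)^{V-2}$. Proposition~\ref{pweights} with $\mathcal I=\{1,2\}$ allows us to drop the factor $1+o(1)$ and the restrictions on~$n$. What remains is
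$$
\frac Q{(\mu^+)^2}\iint e\bigl(-t_0(\theta_1+\theta_2)\bigr)\,\mathcal C(\theta_1,\theta_2)\,d\theta_1d\theta_2 ,
$$
and this is $o(1)$ by Proposition~\ref{ptwo}.
\end{proof}

\section{Proof of Theorem~\ref{thmain}}\label{sproof}

The parameters are chosen in the order $K$, $H$, $A$, $X$. We regard the functional $f\mapsto\mathbb A\langle f\rangle_x$, divided by its total mass $1+o(1)$, as the law of a random pair $(x,N)$. Put
$$
S=\{i:G(N+b_i)=1\}.
$$
We show that conditions (a) and (b) of Theorem~\ref{thshifts} hold together with probability at least~$1/2$.

\subsection{Condition (a)}

Where $w=0$ we have $w^+\le w^+-w^-$. So, by Proposition~\ref{pweights}, the probability that $w(N+b_i)=0$ for some~$i$ is at most $V\eta+o(1)$. By the same proposition, the probability that $p^2\mid N+b_i$ for some~$i$ and some $p\le P$ not dividing~$Q$ is at most
$$
V\sum_{p>HV}p^{-2}+o(1)\le\frac1H+o(1).
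$$
Only $O(x/P)$ integers $N\in(x,2x]$ have $p^2\mid N+b_i$ for some~$i$ and some $p>P$. By~\eqref{esecond} and the Cauchy--Schwarz inequality, they have probability $o(1)$.

Outside these events, for each $i\in S$ the part of $N+b_i$ coprime to~$Q$ is a product of exactly $t_0+t_1+2$ distinct primes. Hence (a) fails with probability $O(1/H)$.

\subsection{Condition (b)}

Fix $d$ and a fibre of~$\Gamma$, and let $i(1),\ldots,i(H)$ be the distinct indices forming its image under~$\iota_d$. We test the thickness of $\{k:i(k)\in S\}$ with $\kappa=1/\bar\nu$ and the majorant $k\mapsto\kappa\nu(N+b_{i(k)})$. By~\eqref{enubar}, $\kappa\le(\log H)^6\le H^{0.01}$. Put
$$
\Phi(\theta)=\sum_{k\le H}\bigl(\kappa\nu(N+b_{i(k)})-1\bigr)e(k\theta).
$$
The integral $\int_0^1|\Phi|^4$ is a sum over the additive quadruples in $[1,H]$. By Proposition~\ref{pfour}, a quadruple in which some entry occurs only once has expectation $O(H^{-4})$. There are $O(H^2)$ other quadruples, each with expectation at most $(\log H)^{O(1)}$. Bernstein's inequality gives $\sup|\Phi|^4\ll H\int_0^1|\Phi|^4$. Hence $\sup|\Phi|^4$ has expectation at most $H^3(\log H)^{O(1)}$, and~\eqref{ethickone} fails with probability at most $H^{-1/6}$.

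By Theorem~\ref{thpairs}, the sum of $G(N+b_{i(k)})-\delta_x$ over a cell has mean square at most $H+H^2(2\eta+o(1))\le2H$. A cell has $H/(K\cdot K!)$ elements, and $\kappa\delta_x\ge0.29$ by Proposition~\ref{pone}. By Chebyshev's inequality, \eqref{ethicktwo} fails with probability $O((\log H)^{12}/H)$.

There are $(2K+1)^K$ fibres. So, for each~$d$, with probability $1-O(H^{-1/6})$ the set $\iota_d^{-1}(S)$ is thick in every fibre. It then contains an admissible triple, by Theorem~\ref{thdens}. By Markov's inequality, (b) fails with probability $O(H^{-1/6})$.

\subsection{Conclusion}

Fix a sufficiently large~$H$. For every large~$X$ we obtain an integer $N>X^{0.99}$ in the class $N_0\bmod Q$ for which (a) and (b) hold. Theorem~\ref{thshifts} gives $n=n_d(N)$ such that $n+h_1$, $n+h_2$, $n+h_3$ have the same exponent pattern. Since $n\to\infty$ with~$X$, Theorem~\ref{thmain} is proved. The shifts $0,1,2$ give Theorem~\ref{thcons}. \qed

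\begin{remark}\label{requant}
For some $x\in[X^{0.99},X]$, the integers~$N$ satisfying (a) and (b) have weight at least $1/3$ under $\langle\cdot\rangle_x$. By~\eqref{esecond} and the Cauchy--Schwarz inequality, there are $\gg x\ell^{-C}$ of them. Each~$n$ arises from at most $q$ of these~$N$, and $n\le3x$. This proves the quantitative statement made after Theorem~\ref{thmain}.
\end{remark}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{CI} M.~Christ, M.~Iliopoulou, Inequalities of Riesz--Sobolev type for compact connected Abelian groups, arXiv:1808.08368.

\bibitem{EM} P.~Erdős, L.~Mirsky, The distribution of values of the divisor function $d(n)$, \textit{Proc. London Math. Soc.} (3) \textbf{2} (1952), 257--271.

\bibitem{FI} J.~Friedlander, H.~Iwaniec, \textit{Opera de Cribro}, Amer. Math. Soc., 2010.

\bibitem{GGP} D.~A.~Goldston, S.~W.~Graham, A.~Panidapu, J.~Pintz, J.~Schettler, C.~Y.~Yıldırım, Small gaps between almost primes, the parity problem, and some conjectures of Erdős on consecutive integers II, arXiv:2003.03661.

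\bibitem{GGPY} D.~A.~Goldston, S.~W.~Graham, J.~Pintz, C.~Y.~Yıldırım, Small gaps between almost primes, the parity problem, and some conjectures of Erdős on consecutive integers, \textit{Int. Math. Res. Not.} (2011), 1439--1450.

\bibitem{GPS} D.~A.~Goldston, A.~Panidapu, J.~Schettler, Small gaps between three almost primes and almost prime powers, arXiv:2103.07500.

\bibitem{Gr} B.~Green, Roth's theorem in the primes, \textit{Ann. of Math.} \textbf{161} (2005), 1609--1636.

\bibitem{GR} B.~Green, I.~Z.~Ruzsa, On the arithmetic Kakeya conjecture of Katz and Tao, \textit{Period. Math. Hungar.} \textbf{78} (2019), 135--151.

\bibitem{HB} D.~R.~Heath-Brown, The divisor function at consecutive integers, \textit{Mathematika} \textbf{31} (1984), 141--149.

\bibitem{Hi} A.~Hildebrand, On consecutive values of the Liouville function, \textit{Enseign. Math.} \textbf{32} (1986), 219--226.

\bibitem{HS} N.~Hindman, D.~Strauss, \textit{Algebra in the Stone--Čech Compactification}, de Gruyter, 1998.

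\bibitem{IK} H.~Iwaniec, E.~Kowalski, \textit{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{Kn} M.~Kneser, Summenmengen in lokalkompakten abelschen Gruppen, \textit{Math. Z.} \textbf{66} (1956), 88--110.

\bibitem{MT} H.~Maier, G.~Tenenbaum, On the set of divisors of an integer, \textit{Invent. Math.} \textbf{76} (1984), 121--128.

\bibitem{MMS} K.~Matomäki, J.~Maynard, X.~Shao, Vinogradov's theorem with almost equal summands, \textit{Proc. London Math. Soc.} \textbf{115} (2017), 323--347.

\bibitem{MR} K.~Matomäki, M.~Radziwiłł, Multiplicative functions in short intervals II, arXiv:2007.04290.

\bibitem{OAI} OpenAI, The joint Dickman law for consecutive integers, preprint, 24 September 2026, \texttt{github.com/openai/math}.

\bibitem{Pi} C.~Pilatte, Improved bounds for the two-point logarithmic Chowla conjecture, arXiv:2310.19357.

\bibitem{SP} J.-C.~Schlage-Puchta, The equation $\omega(n)=\omega(n+1)$, \textit{Mathematika} \textbf{50} (2003), 99--101.

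\bibitem{Ta} T.~Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, \textit{Forum Math. Pi} \textbf{4} (2016), e8.

\bibitem{TTv} T.~Tao, J.~Teräväinen, Value patterns of multiplicative functions and related sequences, \textit{Forum Math. Sigma} \textbf{7} (2019), e33.

\bibitem{TT} T.~Tao, J.~Teräväinen, Quantitative correlations and some problems on prime factors of consecutive integers, arXiv:2512.01739.

\end{thebibliography}
}

\end{document}
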